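\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm}

\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ER}{Erd\H{o}s-R\'{e}nyi}
\newcommand{\err}{\operatorname{err}}
\newcommand{\mcE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Partial Recovery of Inhomogeneous Graph Alignment in Polynomial Time via Semidefinite Core Alignment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that aligns a sparse random graph with a relabeled copy, at a small constant noise rate, when the edge probabilities are unknown and have no prescribed structure.
We ask that a constant fraction of each expected degree come from uncertain edges to vertices of comparable or smaller degree.
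Below logarithmic degree, these edges must also have probability at most $(\log n)^{-4}$.
If all expected degrees are at least $d$, the algorithm misses a fraction $e^{-\Omega(d)}+o(1)$ of the vertices.
A converse shows that the exponent has the optimal order.
Thus growing degree, the information theoretic condition for almost exact recovery of \ER{} graphs, suffices for efficient recovery throughout this class.
The algorithm is a semidefinite relaxation of a variant of the $k$-core alignment estimator.
It also succeeds when an adversary rewires a small constant fraction of the edges at every vertex, provided that degrees are nearly preserved.
\end{abstract}

In graph alignment we observe two noisy versions of one network, with unrelated vertex labels, and try to recover the correspondence.
Cullina, Kiyavash, Mittal, and Poor showed that for sparse correlated \ER{} graphs, almost all of the correspondence can be recovered as soon as the intersection of the two graphs has growing average degree \cite{ckmp}.
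Their $k$-core alignment estimator searches over exponentially many matchings.

For the privacy of real networks, two further things matter.
An attacker has limited time, and the network has communities, geometry, triangles, and hubs, with parameters that nobody knows.
We show that at a small constant noise rate, neither of these changes the threshold.
A single semidefinite program, which is told nothing about the edge probabilities, achieves it.

\subsection*{Related work}
The correlated \ER{} model is due to Pedarsani and Grossglauser \cite{pg}, and its information theoretic limits are well understood \cite{ck,ckmp,wxy,dd}.
R\'acz and Sridhar analyzed the $k$-core estimator on inhomogeneous graphs \cite{rs}, and Vassaux gave further conditions for sparse inhomogeneous models \cite{vassaux}.
These results do not provide efficient algorithms.

For \ER{} graphs, Mao, Rudelson, and Tikhomirov obtained exact recovery in polynomial time at a small constant noise rate \cite{mrt}.
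Methods based on trees succeed when the squared correlation exceeds Otter's constant, including at large constant degree \cite{mwxy,gms,cwy}.
Ding and Li handle every constant correlation when the degree is polynomial \cite{dl}.
Ding, Du, and Li gave low-degree evidence that in sparse graphs the correlation cannot be an arbitrarily small constant \cite{ddl}.
Algorithms for constant correlation are also known for particular structured models, namely block models \cite{ysc,cr} and dense geometric graphs \cite{hjll}.

The closest work is by Ding, Fei, and Wang, who allow arbitrary unknown edge probabilities bounded away from one \cite{dfw}.
Extending the degree profiles of \cite{dmwx}, they achieve exact recovery at noise rate $O(\log^{-2}n)$ and degree $\Omega(\log^2 n)$, and they suggest that constant noise should be achievable.
We take from them the idea of comparing square roots of degrees.
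To our knowledge, no efficient algorithm for unstructured probabilities was known at constant noise, or at degrees below $\log^2 n$.

Guarantees for convex relaxations of graph alignment have required vanishing noise \cite{fmwx,mvvw}.
Li gave an efficient algorithm for dense graphs that tolerates adversarial changes to a submatrix of size $n/(\log n)^{20}$ \cite{li}.
Without noise, Anastos, Kwan, and Moore showed that a sparse random perturbation makes any graph easy to label canonically \cite{akm}.

Our program uses the constraints of Zhao, Karisch, Rendl, and Wolkowicz for quadratic assignment \cite{zkrw}.
The use of Grothendieck's inequality on sparse graphs follows Gu\'edon and Vershynin \cite{gv}.
Bounding sums of tensor products through their moments is an idea from operator spaces and quantum expanders \cite{ht,pisier}.
The one deep result that we rely on is Lata\l a's bound for randomly signed graphs \cite{latala}.

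\section{Model}
\subsection{Notation}
All graphs are simple, have a vertex set $V$ of size $n\ge3$, and are identified with their adjacency matrices.
A matching is a subset of $V\times V$ with at most one pair in each row and each column.
For a matching $\nu$, the aligned intersection $G_a\wedge_\nu G_b$ has vertex set $\nu$, and joins $(u,v)$ to $(w,z)$ when $uw$ is an edge of $G_a$ and $vz$ is an edge of $G_b$.
The $k$-core of a graph is its largest subgraph of minimum degree at least $k$.

Logarithms are natural, and $\|\cdot\|$ is the Euclidean or the operator norm.
Sums over several vertices run over ordered tuples.
We fix an integer $K\ge2$.
Constants hidden in $O(\cdot)$ depend only on $K$.

\subsection{Correlated graphs}
Let $P=(p_{uw})$ be a symmetric matrix with entries in $[0,1]$ and zero diagonal.
The expected degree of $u$ is $d_u=\sum_w p_{uw}$.

\begin{definition}
Graphs $A$ and $B$ are \emph{correlated with probabilities $P$ and noise $\epsilon_0$} if the variables $(A_{uw},B_{uw})$ are independent over unordered pairs $\{u,w\}$, and
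\[
\E A_{uw}=\E B_{uw}=p_{uw},\qquad \Pr[A_{uw}\ne B_{uw}]\le\epsilon_0\,p_{uw}.
\]
\end{definition}
For example, take any parent graph with independent edges, and form each copy by keeping every edge with probability $1-\epsilon_0/2$.

The following notion describes the vertices to which our guarantee applies.
It involves a large constant $C=C(K)$.

\begin{definition}
A pair $\{u,w\}$ is \emph{usable} if $p_{uw}\le(\log n)^{-4}$ or $\max(d_u,d_w)\ge C\log n$.
Let $L_u$ be the set of $w\neq u$ such that $\{u,w\}$ is usable and $d_w\le Kd_u$.
The vertex $u$ is \emph{exposed} if $d_u\ge C$ and
\begin{equation}\label{exposed}
\sum_{w\in L_u}p_{uw}(1-p_{uw})\ge\frac{d_u}{K}.
\end{equation}
\end{definition}
For a suitable $K$ and large $n$, every vertex is exposed in each of the following cases.
\begin{itemize}
\item The entries of $P$ are at most $(\log n)^{-4}$, and the expected degrees are at least $C$ and within a constant factor of each other. The matrix is otherwise arbitrary.
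\item The entries are at most $1/2$, and the expected degrees are at least $C\log n$ and within a constant factor of each other. An example is a random half of the edges of \emph{any} regular graph of degree at least $2C\log n$.
\item The graph is the union of an arbitrary graph of maximum degree $d$ and $G(n,d/n)$, where $2C\le d\le n/2$.
\item The graph is a Chung-Lu graph with probabilities at most $1/2$ and expected degrees at least $C$, and a constant fraction of the total degree lies on vertices within a constant factor of the minimum degree. This allows power laws with finite mean.
\end{itemize}
Block models, graphons, and soft geometric graphs are treated by conditioning on their latent variables.

\subsection{Estimating a planted alignment}
We observe $G_a=A$ and the graph $G_b$ obtained by relabeling $B$ with a uniformly random bijection $\mu$.
An estimator returns a matching $\hat\mu$, and its error is $|\mu\setminus\hat\mu|$.
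Recovery is exact if the error is zero and almost exact if it is $o(n)$.
It is error-free if $\hat\mu\subseteq\mu$.

Our analysis applies to every near-optimal solution of a program that does not depend on the labels.
Outside Section~\ref{sec:converse} we therefore take $\mu$ to be the identity, so that $G_b=B$.
A pair $(u,v)$ is \emph{wrong} if $u\ne v$.
We write $D_u$ and $D'_u$ for the degrees of $u$ in $A$ and in $B$.

\subsection{Semidefinite core alignments}
\begin{definition}
A \emph{vector matching} is a family of vectors $(x_{uv})_{u,v\in V}$ whose inner products $Y(uv,wz)=\ip{x_{uv}}{x_{wz}}$ are nonnegative, and are zero whenever exactly one of $u=w$ and $v=z$ holds.
The \emph{mass} of $(u,v)$ is $y_{uv}=\|x_{uv}\|^2$, and the mass of row $u$ is $\sum_v y_{uv}$.
It is a \emph{vector bijection} if there is a unit vector $x_0$ with $\sum_v x_{uv}=x_0$ for every $u$ and $\sum_u x_{uv}=x_0$ for every $v$.
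\end{definition}
Multiplying each vector by its own nonnegative scalar preserves the vector matching property.
In a vector bijection every row and column has mass one.
Also $\ip{x_{uv}}{x_0}=y_{uv}$, so for every fixed $w$ and every fixed $z$ respectively,
\begin{equation}\label{marginals}
\sum_z Y(uv,wz)=y_{uv},\qquad \sum_w Y(uv,wz)=y_{uv}.
\end{equation}

A $k$-core alignment asks every matched pair to have many matched neighbors.
We scale this requirement with the degree, and we count only neighbors whose own degrees agree closely.
Fix a small $\epsilon=\epsilon(K)>0$.
Call $(w,z)$ \emph{compatible} if $|\sqrt{D_w}-\sqrt{D'_z}|\le\epsilon$, and let
\[
N_{uv}=\sum_{(w,z)\text{ compatible}}Y(uv,wz)A_{uw}B_{vz},\qquad m_{uv}=\max(D_u,D'_v,1).
\]

\begin{definition}
The \emph{deficiency} of a vector bijection is
\[
\sum_{u,v}\max\Big(0,\ (1-\epsilon)y_{uv}-\frac{N_{uv}}{m_{uv}}\Big).
\]
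The \emph{semidefinite core estimator} finds a vector bijection whose deficiency is within $1/n$ of the minimum, and returns $\hat\mu=\{(u,v):y_{uv}>1/2\}$.
\end{definition}
The output is a matching because row and column masses are one.
The minimization is a semidefinite program in the $n^2\times n^2$ matrix $Y$.
Its feasible set depends only on $n$, and the average of all bijections lies in its relative interior \cite{zkrw}.
The ellipsoid method therefore computes the estimator in polynomial time \cite{gls}.

\begin{definition}
A vertex $u$ is \emph{faithful} if at least $(1-\epsilon)m_{uu}$ vertices $w$ have $A_{uw}=B_{uw}=1$ and $(w,w)$ compatible.
Let $n_f$ be the number of unfaithful vertices.
\end{definition}
The true alignment is a vector bijection with deficiency at most $n_f$.

\subsection{Results}
Our bounds are stated in terms of
\[
\err(P)=|\{u: u\text{ not exposed}\}|+\sum_u e^{-2d_u/C}+\frac{|\{u:d_u<C\log n\}|}{\sqrt{\log n}}+\frac1n .
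\]
For every $K$ there are positive constants $\epsilon$, $\epsilon_0$, and $C$ for which the next three theorems hold.

\begin{theorem}[Achievability]\label{thm:main}
For every $P$, if $A$ and $B$ are correlated with probabilities $P$ and noise $\epsilon_0$, then the semidefinite core estimator satisfies
\[
\E|\mu\setminus\hat\mu|\le O(\err(P)).
\]
\end{theorem}
Suppose that every vertex is exposed, and let $d=\min_u d_u$.
Then the expected fraction of errors is $O(e^{-2d/C})+o(1)$.
This gives partial recovery at large constant degree and almost exact recovery whenever $d\to\infty$.
If $d\ge C\log n$, then $\err(P)=O(1/n)$, so recovery is exact with probability $1-O(1/n)$.

The randomness of the noise plays almost no role.

\begin{theorem}[Adversarial noise]\label{thm:adv}
For every $P$, let $A$ have independent edges with probabilities $P$.
There is a random variable $\Theta$, determined by $A$, with $\E\Theta\le O(\err(P))$, such that for \emph{every} graph $B$ the semidefinite core estimator satisfies
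\[
|\mu\setminus\hat\mu|\le\Theta+O(n_f).
\]
\end{theorem}
For instance, an adversary who sees $A$ may rewire an $\epsilon$ fraction of the edges at every vertex while preserving degrees.
It may instead make up to $\epsilon\sqrt{D_u}$ arbitrary edits at each vertex $u$.
In both cases every vertex with $D_u\ge1$ is faithful.

A peeling step yields the error-free form of recovery studied in \cite{ckmp}.

\begin{theorem}[Error-free recovery]\label{thm:free}
In the setting of Theorem~\ref{thm:main}, suppose that $d\le d_u\le Kd$ and $p_{uw}\le n^{-1/K}$ for all $u,w$, where $d\to\infty$.
Let $k$ be the average degree of $G_a$ divided by $32K$.
With probability $1-o(1)$, the $k$-core of $G_a\wedge_{\hat\mu}G_b$ consists of $n-o(n)$ pairs, all of them correct.
\end{theorem}
Section~\ref{sec:ach} proves these three theorems.

\begin{theorem}[Converse]\label{thm:converse}
Let $A$ and $B$ be correlated with probabilities $P$ and any noise, where all $p_{uw}\le1/2$.
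Every estimator, even one that knows $P$, satisfies
\[
\E|\mu\setminus\hat\mu|\ge\sum_u e^{-2d_u}-1 .
\]
\end{theorem}
Section~\ref{sec:converse} gives the proof.
So the second term of $\err(P)$ is necessary, up to the constant in the exponent.

These results have three limitations.
First, $\epsilon_0$ is a small constant, and we do not reach Otter's threshold.
Second, a vertex whose neighbors almost all have much larger degree is not exposed.
Such vertices occur in very unbalanced bipartite graphs, which \cite{dfw} does cover at vanishing noise, so we settle the constant noise question of \cite{dfw} only under \eqref{exposed}.
Third, below logarithmic degree we use only pairs of small probability.
Some restriction is needed there, since a graph made of many components of bounded size cannot be aligned.

\subsection{Product graphs}
This subsection is motivation only.
The pairs $(u,v)$ are the vertices of the tensor product of $G_a$ and $G_b$, and $\sum_{u,v} N_{uv}$ is a quadratic form on this product.
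If both graphs are locally $d$-regular trees, the product has spectral radius about $4d$ even locally.
The true alignment has degree only $d$, so a spectral bound excludes nothing.

Degree fluctuations change this.
They divide each neighborhood into about $1/\epsilon$ classes, and restricting to compatible pairs reduces the spectral radius to a small multiple of $d$.
For general $P$ this spectral bound is false, because $P\otimes P$ can have many eigenvalues of order $d^2$.
The orthogonality constraints of a vector matching make those eigenvalues harmless.

\subsection{Proof outline}
We show that a vector bijection of low deficiency has little mass on wrong pairs.
First we eliminate $B$: apart from some exceptional mass, the wrong pairs behave like an approximate automorphism of $A$ that nearly preserves degrees (Section~\ref{sec:sound}).
Distinct vertices have different neighborhoods, so a wrong pair forces many other pairs to be wrong.
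An approximate automorphism with this property would make the centered matrix $A-P$ correlate with a rearranged copy of $A$.

The main step rules out such a correlation (Section~\ref{sec:overlap}).
For fixed degree classes and an independent second graph, we bound its expectation by splitting each block of the second graph at a singular value threshold.
The correlation concentrates well enough for a union bound over all vertex subsets and all assignments of degree classes.
This removes the dependence between degrees and edges.
Because the bound applies to all subsets, we can apply it to each level set of the wrong mass.
The result is an inequality that is linear in that mass, so the error does not stall at a constant fraction (Section~\ref{sec:proofs}).

\section{Achievability}\label{sec:ach}
We choose the constants in the following order.
Let $M=60K$, and let $c_0\ge1$ be the absolute constant of Lemma~\ref{lem:fixed}.
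Put
\[
\eta=35\epsilon\sqrt K,\qquad\gamma=c_0\eta^{1/4},
\]
and take $\epsilon$ rational and small enough that
\begin{equation}\label{constants}
144M^2\sqrt\gamma\le\frac1{20K}.
\end{equation}
In particular $\epsilon\le\gamma\le1/2$ and $24\epsilon\le1/(20K)$.
Then take $\epsilon_0$ sufficiently small, and finally $C$ sufficiently large.
We may assume that $n$ is large in terms of $K$, since otherwise $n=O(1/n)$.

\subsection{Typical vertices}
Let $W_{uw}=A_{uw}-p_{uw}$ if $\{u,w\}$ is usable, and $W_{uw}=0$ otherwise.
The \emph{color} of $w$ is
\[
\chi(w)=\big\lfloor\sqrt{D_w}/(2\epsilon)\big\rfloor .
\]
Call $(w,z)$ \emph{similar} if $|\chi(w)-\chi(z)|\le1$.
These notions do not involve $B$.

\begin{definition}
A vertex $u$ is \emph{typical} if it is exposed and satisfies the following.
\begin{enumerate}
\item[(T1)] $d_u/2\le D_u\le2d_u$.
\item[(T2)] For every $v\ne u$ with $d_v\le6d_u$, we have $\sum_{w\in L_u}|W_{uw}|\,|A_{uw}-A_{vw}|\ge d_u/(4K)$.
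\item[(T3)] For every color $\alpha$, the sum of $p_{uw}$ over exposed $w$ with $d_w\le M^2d_u$, $D_w\le2d_w$, and $\chi(w)=\alpha$ is at most $\eta d_u$.
\end{enumerate}
Let $\Xi=\sum_{u\text{ not typical}}(1+D_u/d_u)$, with $0/0=0$.
\end{definition}
By (T1), a typical vertex has
\begin{equation}\label{rowsum}
\sum_w|W_{uw}|\le D_u+d_u\le3d_u .
\end{equation}

\begin{lemma}\label{lem:typical}
$\E\Xi\le O(\err(P))$.
\end{lemma}
\begin{lemma}\label{lem:faithful}
If $A$ and $B$ are correlated with noise $\epsilon_0$ and $d_u\ge C$, then $u$ is unfaithful with probability at most $e^{-2d_u/C}$.
\end{lemma}
The proofs are in Appendices~\ref{app:typical} and~\ref{app:faithful}.
Both use the following Chernoff bound.

\begin{lemma}\label{lem:read}
Let $X_i\in[0,1]$ be functions of independent variables, where each variable affects at most two of the $X_i$.
If $\sum_i\E X_i\le m$, then for all $\lambda>0$,
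\[
\Pr\Big[\sum_iX_i\ge t\Big]\le\exp\Big(-\lambda t+\frac{e^{2\lambda}-1}{2}\,m\Big).
\]
In particular, this probability is at most $e^{-t+3.2m}$.
\end{lemma}
\begin{proof}
Finner's inequality \cite{finner} states that $\E\prod_if_i\le\prod_i(\E f_i^2)^{1/2}$ for nonnegative functions with this dependence structure.
Take $f_i=e^{\lambda X_i}$, use $\E e^{2\lambda X_i}\le1+(e^{2\lambda}-1)\E X_i$, and apply Markov's inequality.
\end{proof}

\subsection{Sound pairs}\label{sec:sound}
Fix $A$, $B$, and the vector bijection found by the estimator.
Its deficiency is at most $n_f+1/n$.

\begin{definition}
A pair $(u,v)$ is \emph{sound} if it is wrong, $y_{uv}>0$, both $u$ and $v$ are typical, $v$ is faithful, and $N_{uv}\ge(1-2\epsilon)m_{uv}y_{uv}$.
Let $\rho$ be the total mass of the sound pairs, and $\Lambda$ the total mass of the other wrong pairs.
\end{definition}
A pair that fails the last condition contributes at least $\epsilon y_{uv}$ to the deficiency.
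Each row and column has mass one, so
\begin{equation}\label{Lambda}
\Lambda\le2\Xi+n_f+\frac{n_f+1/n}{\epsilon}.
\end{equation}
If $(u,u)\notin\hat\mu$, then row $u$ has wrong mass at least $1/2$.
Hence
\begin{equation}\label{errors}
|\mu\setminus\hat\mu|\le2(\rho+\Lambda).
\end{equation}

To bound $\rho$, we measure the failure of a pair of pairs to preserve $A$ by
\[
b(uv,wz)=A_{uw}+A_{vz}-2A_{uw}A_{vz}\,\ind[(w,z)\text{ similar}].
\]
Note that $b(uv,wz)\ge|A_{uw}-A_{vz}|$.

\begin{lemma}\label{lem:sound}
If $(u,v)$ is sound, then $D_v\le3d_u$, $d_v\le6d_u$, and
\[
\sum_{w,z}Y(uv,wz)\,b(uv,wz)\le24\epsilon\,d_uy_{uv}.
\]
\end{lemma}
\begin{proof}
Let $m=m_{uv}/(1-\epsilon)$.
By \eqref{marginals}, $N_{uv}\le D_uy_{uv}$, so $(1-2\epsilon)m_{uv}\le D_u\le2d_u$ and $m\le3d_u$.
Since $v$ is faithful, $(1-\epsilon)m_{vv}\le D'_v\le m_{uv}$.
Thus $m_{vv}\le m$, and both $D_u$ and $D_v$ are at most $m$.
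Together with (T1) for $v$, this gives the first two claims.

All but at most $\epsilon m$ of the neighbors $z$ of $v$ in $B$ have $A_{vz}=1$ and $(z,z)$ compatible.
For such $z$, if $(w,z)$ is compatible then $|\sqrt{D_w}-\sqrt{D_z}|\le2\epsilon$, so $(w,z)$ is similar.
By \eqref{marginals}, each remaining $z$ contributes at most $y_{uv}$ to $N_{uv}$.
Therefore
\[
\sum_{(w,z)\text{ similar}}Y(uv,wz)A_{uw}A_{vz}\ge N_{uv}-\epsilon my_{uv}\ge(1-4\epsilon)my_{uv}.
\]
By \eqref{marginals} again, the sum in the lemma is at most $(D_u+D_v)y_{uv}-2(1-4\epsilon)my_{uv}\le8\epsilon my_{uv}$.
\end{proof}

\subsection{Overlap bounds}\label{sec:overlap}
We begin with the case in which the colors and the second graph are fixed.

\begin{lemma}\label{lem:fixed}
There is an absolute constant $c_0$ with the following property.
Let $0<\eta\le1$ and $\Delta\ge\eta^{-2}$, and let $n$ be large in terms of $\eta$.
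Let $R\subseteq V$ be partitioned into classes $R_\alpha$.
Let $H$ be a graph on $R$ with independent edges, whose probabilities satisfy
\[
\sum_wq_{uw}\le\Delta,\qquad\sum_{w\in R_\beta}q_{uw}\le\eta\Delta\qquad\text{for all }u,\beta.
\]
Assume that either $\eta\Delta\ge\log n$ or all $q_{uw}\le(\log n)^{-4}$.
Let $F$ be a fixed graph on $V$.
Let $T_\alpha$ be sets of vertices whose degrees in $F$ are at most $\Delta$, with each vertex in at most three of the sets.
Then
\begin{equation}\label{fixed}
\E\sup_x\sum_{u,v,w,z}Y(uv,wz)(H_{uw}-q_{uw})F_{vz}\le c_0\eta^{1/4}\Delta|R|,
\end{equation}
where $x$ ranges over vector matchings supported on $\bigcup_\alpha R_\alpha\times T_\alpha$ with row masses at most one.
\end{lemma}
The proof is in Appendix~\ref{app:fixed}.
We will often use that, when row masses are at most one,
\begin{equation}\label{coef}
0\le\sum_{v,z}Y(uv,wz)F_{vz}\le\Big\langle\sum_vx_{uv},\sum_zx_{wz}\Big\rangle\le1
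\end{equation}
for every graph $F$ and all $u,w$.

For integers $j\ge0$, define the overlapping degree windows
\[
V_j=\{u\text{ exposed}:M^j\le d_u<M^{j+2}\},\qquad\Delta_j=3M^{j+2}.
\]
Each vertex lies in at most two windows.

\begin{definition}
A set $R\subseteq V_j$ of typical vertices is \emph{bad} if one of the following statements fails.
\begin{enumerate}
\item[(i)] Every vector matching with row masses at most one, supported on similar wrong pairs $(u,v)$ with $u\in R$ and $D_v\le\Delta_j$, satisfies
\[
\sum_{u,v,w,z}Y(uv,wz)W_{uw}A_{vz}\le17\gamma\Delta_j|R|.
\]
\item[(ii)] All vectors $(\xi_u)_{u\in R}$ of norm at most one satisfy $-\sum_{u,w\in R}W_{uw}\ip{\xi_u}{\xi_w}\le6\gamma\Delta_j|R|$.
\end{enumerate}
Let $s_j$ be the largest size of a bad subset of $V_j$, or zero if there is none.
\end{definition}

\begin{lemma}\label{lem:bad}
$\E s_j\le11\,|V_j|\,e^{-\gamma^2\Delta_j/2}$.
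\end{lemma}
\begin{proof}
Assume that $V_j\ne\varnothing$, so that $\Delta=\Delta_j\ge C$.
Fix $R\subseteq V_j$ of size $r\ge1$.

We use a standard martingale bound.
Let $Z$ be a function of independent Bernoulli variables $H_e$ whose means $q_e$ sum to at most $\Delta r/2$, and suppose that changing one variable changes $Z$ by at most $2$.
The Doob increments of $Z$ have the form $a_e(H_e-q_e)$, with $a_e$ predictable and $|a_e|\le2$.
Since $\E e^{a(H_e-q_e)}\le e^{q_ea^2}$ for $|a|\le1$,
\begin{equation}\label{mgf}
\E e^{\gamma(Z-\E Z)}\le e^{2\gamma^2\Delta r}.
\end{equation}

\emph{Statement (ii).}
For fixed signs $\sigma_u$ and $\sigma'_w$, inequality \eqref{mgf} shows that $\sum_{u,w\in R}W_{uw}\sigma_u\sigma'_w$ exceeds $3\gamma\Delta r$ with probability at most $e^{-\gamma^2\Delta r}$.
By Grothendieck's inequality, replacing the signs by vectors of norm at most one increases the maximum by a factor less than $2$ \cite{an}.
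So (ii) fails with probability at most $4^re^{-\gamma^2\Delta r}$.

\emph{Statement (i).}
Fix a guess $\kappa$ for the colors on $R$, and let $R_\alpha=\{u\in R:\kappa(u)=\alpha\}$.
Call $\kappa$ \emph{spread} if $\sum_{w\in R_\beta}p_{uw}\le\eta\Delta$ for all $u\in R$ and all $\beta$.
If the vertices of $R$ are typical, then (T1) and (T3) show that their true coloring is spread and belongs to a fixed list of at most $(\Delta+1)^r$ guesses.

Fix a spread $\kappa$, and extend it by $\kappa(v)=\chi(v)$ for $v\notin R$.
Let $Z_\kappa$ be the supremum of the sum in (i) when similarity is defined by $\kappa$.
In that sum, a nonzero term with $\{u,w\}=\{v,z\}$ has $v=w$ and $z=u$, because $u\neq v$.
Such terms contribute at most $\sum_{u,w}\ip{x_{uw}}{x_{wu}}\le r$.

To decouple the other terms, let $\mcE$ contain each unordered pair of vertices independently with probability $1/2$.
Let $H$ consist of the edges of $A$ that are usable, lie inside $R$, and belong to $\mcE$.
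Let $F$ consist of the edges of $A$ outside $\mcE$.
Let $T_\alpha$ be the set of $v$ with $|\kappa(v)-\alpha|\le1$ and degree at most $\Delta$ in $F$.
Write $Z_\mcE$ for the supremum in \eqref{fixed} with these data.
For two distinct unordered pairs, the first is in $\mcE$ and the second is not with probability $1/4$.
Hence
\[
Z_\kappa\le r+4\E_\mcE Z_\mcE .
\]

Condition on $\mcE$ and on all entries of $A$ other than the potential edges of $H$.
This fixes $F$.
It also fixes the colors outside $R$, and hence the sets $T_\alpha$.
If $\eta\Delta<\log n$, then every vertex of $V_j$ has $d_u<C\log n$, so the usable pairs in $R$ have probability at most $(\log n)^{-4}$.
Thus Lemma~\ref{lem:fixed} applies, and the conditional mean of $Z_\mcE$ is at most $\gamma\Delta r$.
By \eqref{coef}, one edge of $H$ changes $Z_\mcE$ by at most $2$.
Now \eqref{mgf} and Jensen's inequality give
\[
\E e^{\gamma(Z_\kappa-r)/4}\le\E e^{\gamma Z_\mcE}\le e^{3\gamma^2\Delta r}.
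\]
Since $\gamma\Delta\ge1$, we obtain $\Pr[Z_\kappa>17\gamma\Delta r]\le e^{-\gamma^2\Delta r}$.

\emph{Union bound.}
Because $C$ is large, $R$ is bad with probability at most
\[
\big(4^r+(\Delta+1)^r\big)e^{-\gamma^2\Delta r}\le e^{-\gamma^2\Delta r/2}.
\]
Let $h=e\,|V_j|\,e^{-\gamma^2\Delta/2}$.
Some set of size $r$ is bad with probability at most $(h/r)^r$.
Therefore
\[
\E s_j\le2h+\sum_{r>2h}r(h/r)^r\le2h+h\sum_{r\ge1}2^{1-r}=4h.\qedhere
\]
\end{proof}

\subsection{The mass of the sound pairs}\label{sec:proofs}
\begin{lemma}\label{lem:rho}
For every $A$ and $B$, we have $\rho\le O\big(\Lambda+\Xi+\sum_js_j\big)$.
\end{lemma}
\begin{proof}
Let $\xi_u$ be the sum of $x_{uv}$ over the sound pairs in row $u$.
Put $r_u=\|\xi_u\|^2$ and $g_{uw}=\ip{\xi_u}{\xi_w}$.
Then $r_u\le1$, $\sum_ur_u=\rho$, and $r_u=0$ unless $u$ is typical.
By \eqref{marginals}, $0\le g_{uw}\le\min(r_u,r_w)$.
We bound the following quantity from both sides:
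\[
\Gamma=\sum_{u\text{ typical}}\frac1{d_u}\sum_{w\in L_u}|W_{uw}|\,g_{uw}.
\]

\emph{Lower bound.}
Let $(u,v)$ be sound.
By \eqref{marginals}, (T2), and Lemma~\ref{lem:sound},
\begin{align*}
\sum_{w\in L_u}|W_{uw}|\sum_{z\ne w}Y(uv,wz)
&\ge\sum_{w\in L_u}|W_{uw}|\,|A_{uw}-A_{vw}|\,\big(y_{uv}-Y(uv,ww)\big)\\
&\ge\Big(\frac1{4K}-24\epsilon\Big)d_uy_{uv}\ \ge\ \frac{d_uy_{uv}}{5K}.
\end{align*}
Divide by $d_u$ and sum over the sound pairs $(u,v)$.
On the left, the terms in which $(w,z)$ is sound add up to $\Gamma$.
Any other wrong pair $(w,z)$ contributes at most
\[
y_{wz}\sum_{u:\,w\in L_u}\frac{|W_{uw}|}{d_u}\le Ky_{wz}\Big(1+\frac{D_w}{d_w}\Big).
\]
The last factor is at most $3$ if $w$ is typical, and the atypical rows are accounted for by $\Xi$.
So
\begin{equation}\label{lower}
\frac{\rho}{5K}\le\Gamma+3K\Lambda+K\Xi .
\end{equation}

\emph{Reduction to one window.}
By \eqref{rowsum} and $g_{uw}\le r_w$, the terms of $\Gamma$ with $d_u>Md_w$ add up to at most $3\rho/M=\rho/(20K)$.
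In every other nonzero term, $d_u$ and $d_w$ are within a factor $M$, so $u$ and $w$ lie in a common window.
Thus
\begin{equation}\label{windows}
\Gamma\le\frac{\rho}{20K}+\sum_jM^{-j}\Gamma_j,\qquad\Gamma_j=\sum_{u,w\in V_j}|W_{uw}|\,g_{uw}.
\end{equation}
Fix $j$, and write $\Delta=\Delta_j$ and $\rho_j=\sum_{u\in V_j}r_u$.
Until the last step, $u$ and $w$ range over the vertices of $V_j$ with positive $r_u$ and $r_w$.
Let
\[
\phi_{uw}=\frac{\min(r_u,r_w)}{\sqrt{r_ur_w}}\le1,\qquad\theta=6\sqrt\gamma .
\]
If $\phi_{uw}<\theta$, then $g_{uw}\le\min(r_u,r_w)\le\theta(r_u+r_w)$.
Using \eqref{rowsum}, we get
\begin{equation}\label{ratio}
\Gamma_j\le2\theta\Delta\rho_j+\frac1\theta\sum_{u,w}\phi_{uw}|W_{uw}|\,g_{uw}.
\end{equation}

\emph{Passing to the overlap.}
We have $|W_{uw}|=2W_{uw}A_{uw}-W_{uw}$.
Checking the four values of $(A_{uw},A_{vz})$ shows that
\[
\big|A_{uw}-A_{vz}\,\ind[(u,v)\text{ and }(w,z)\text{ are similar}]\big|\le b(uv,wz)+b(wz,uv).
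\]
Weight the right side by $Y(uv,wz)$ and sum over sound pairs with rows in $V_j$.
By Lemma~\ref{lem:sound}, the result is at most $48\epsilon\sum_ud_ur_u\le16\epsilon\Delta\rho_j$.
Hence
\begin{equation}\label{split}
\sum_{u,w}\phi_{uw}|W_{uw}|\,g_{uw}\le2\sum\nolimits^*\phi_{uw}Y(uv,wz)W_{uw}A_{vz}-\sum_{u,w}\phi_{uw}W_{uw}g_{uw}+32\epsilon\Delta\rho_j,
\end{equation}
where $\sum^*$ runs over $(u,v)$ and $(w,z)$ that are both sound and similar.

\emph{Level sets.}
For $0<t<1$ let $R_t=\{u\in V_j:r_u>t\}$.
Then
\[
\int_0^1|R_t|\,dt=\rho_j,\qquad\int_0^1\frac{\ind[u,w\in R_t]}{\sqrt{r_ur_w}}\,dt=\phi_{uw}.
\]
Apply (i) to the vectors $x_{uv}/\sqrt{r_u}$, restricted to the sound similar pairs with $u\in R_t$.
These have $D_v\le\Delta$ by Lemma~\ref{lem:sound}.
Apply (ii) to the vectors $\xi_u/\sqrt{r_u}$ with $u\in R_t$.
If $R_t$ is bad, use instead the bound $\Delta|R_t|\le\Delta s_j$ for both sums, which follows from \eqref{rowsum} and \eqref{coef}.
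Integrating over $t$ bounds the right side of \eqref{split} by
\[
(34\gamma+6\gamma+32\epsilon)\Delta\rho_j+3\Delta s_j\le72\gamma\Delta\rho_j+3\Delta s_j .
\]
Then \eqref{ratio} gives $\Gamma_j\le24\sqrt\gamma\,\Delta\rho_j+O(\Delta s_j)$.

Finally, $M^{-j}\Delta_j=3M^2$ and $\sum_j\rho_j\le2\rho$.
By \eqref{windows} and \eqref{constants}, $\Gamma\le\rho/(10K)+O(\sum_js_j)$.
Comparing with \eqref{lower} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adv}]
By \eqref{Lambda}, \eqref{errors}, and Lemma~\ref{lem:rho}, we can take $\Theta$ to be a constant multiple of $\Xi+\sum_js_j+1/n$.
This depends only on $A$.
Lemma~\ref{lem:typical} bounds $\E\Xi$.
Since $\Delta_j\ge3d_u$ for $u\in V_j$, Lemma~\ref{lem:bad} gives $\sum_j\E s_j\le22\sum_ue^{-\gamma^2d_u}\le22\sum_ue^{-2d_u/C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Vertices with $d_u<C$ are not exposed, so Lemma~\ref{lem:faithful} gives $\E n_f\le\err(P)$.
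Apply Theorem~\ref{thm:adv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
For large $n$ every vertex is exposed, and $\err(P)=o(n)$.
The following statements hold with probability $1-o(1)$.
The average degree is between $d/2$ and $2Kd$, so $k_0\le k\le d/16$, where $k_0=d/(64K)$.
The set $U$ of correctly matched vertices has size $n-o(n)$.
By Lemmas~\ref{lem:typical} and~\ref{lem:faithful}, all but $o(n)$ vertices have degree at least $d/3$ in the true intersection $I=G_a\wedge_\mu G_b$.
Since $\E\sum_uD_u^2=O(d^2n)$, the Cauchy-Schwarz inequality shows that $o(dn)$ edges leave $U$.
So all but $o(n)$ vertices of $U$ have degree at least $d/4$ in the induced graph $I[U]$.

Let $Q$ be the set of vertices removed in peeling $I[U]$ to its $k$-core.
Each removal deletes fewer than $k$ edges, so the degrees in $I[U]$ of the vertices of $Q$ sum to at most $2k|Q|\le d|Q|/8$.
At least half of $Q$ therefore has degree below $d/4$, and $|Q|=o(n)$.
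The $k$-core of $G_a\wedge_{\hat\mu}G_b$ contains that of $I[U]$, so it has the required size.

To exclude errors, we use the union bound of \cite{ckmp}.
Fix a matching $\nu'$ of $s\ge1$ wrong pairs, and let $\nu$ be $\nu'$ together with all correct pairs that do not conflict with it.
If $\nu'$ is the wrong part of the $k$-core, then at least $k_0s/2$ edges of $G_a\wedge_\nu G_b$ touch $\nu'$.
At most $s/2$ of these come from a vertex pair $e$ with $\nu(e)=e$.
The rest are counted by indicators $A_eB_{\nu(e)}$ with $\nu(e)\ne e$.
Their means sum to at most $sKd\,n^{-1/K}$, and each variable $(A_f,B_f)$ affects at most two of them.
Lemma~\ref{lem:read} with $e^{2\lambda}=n^{1/K}$ bounds the probability by
\[
\exp\Big(-\frac{(k_0-1)s\log n}{4K}+\frac{sKd}{2}\Big)\le n^{-3s}
\]
for large $n$.
There are at most $n^{2s}$ choices of $\nu'$, and $\sum_{s\ge1}n^{-s}=o(1)$.
\end{proof}

\section{Converse}\label{sec:converse}
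As in \cite{ckmp}, the obstruction comes from isolated vertices.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $J$ be the set of isolated vertices of $B$.
Since $1-p\ge e^{-2p}$ for $p\le1/2$, we have $\E|J|\ge\sum_ue^{-2d_u}$.
Condition on $A$, on $B$, and on the restriction of $\mu$ to $V\setminus J$.
This determines both observed graphs, while $\mu$ on $J$ remains a uniformly random bijection onto the unused labels.
Each vertex of $J$ is thus matched correctly with probability at most $1/|J|$.
The conditional expected error is at least $|J|-1$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:typical}}\label{app:typical}
\begin{proof}
Let $u$ be exposed.
By the Chernoff bound, (T1) fails with probability at most $2e^{-d_u/8}$.

For (T2), suppose first that $d_u\ge C\log n/K$.
Fix $v\ne u$.
The terms with $w\in L_u\setminus\{v\}$ are independent and lie in $[0,1]$.
Given either value of $A_{vw}$, the term for $w$ has mean $p_{uw}(1-p_{uw})$.
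By \eqref{exposed}, the total mean is at least $d_u/K-1\ge d_u/(2K)$.
So the sum is below $d_u/(4K)$ with probability at most $e^{-d_u/(16K)}$.
There are at most $n\le e^{Kd_u/C}$ choices of $v$, so (T2) fails with probability at most $e^{-d_u/(32K)}$.

Suppose instead that $d_u<C\log n/K$.
Every $w\in L_u$ then has $d_w<C\log n$, and hence $p_{uw}\le(\log n)^{-4}$.
By \eqref{exposed}, we have $\sum_{w\in L_u}A_{uw}(1-p_{uw})\ge d_u/(2K)$ except with probability $e^{-d_u/(8K)}$.
The probability that some $v\neq u$ with $d_v\le6d_u$ shares two neighbors in $L_u$ with $u$ is at most
\[
\sum_{w\in L_u}p_{uw}\sum_{v:\,d_v\le6d_u}p_{wv}\sum_{w'\in L_u}p_{vw'}p_{w'u}\le\frac{6Kd_u^3}{(\log n)^4}=O\Big(\frac1{\log n}\Big).
\]
If neither failure occurs, every sum in (T2) is at least $d_u/(2K)-1\ge d_u/(4K)$.

For (T3), let $w$ be exposed.
Then $D_w$ has variance $\sigma^2\ge d_w/K$.
Its characteristic function has modulus at most $e^{-\sigma^2(1-\cos t)}\le e^{-2\sigma^2t^2/\pi^2}$ on $[-\pi,\pi]$.
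By Fourier inversion, each value of $D_w$ has probability at most $1/\sigma$.
At most $6\epsilon\sqrt{d_w}+1\le7\epsilon\sqrt{d_w}$ integers in $[0,2d_w]$ produce any given color $\alpha$.
Hence
\[
\Pr[D_w\le2d_w,\ \chi(w)=\alpha]\le7\epsilon\sqrt K=\eta/5 .
\]
Each edge affects two degrees, so Lemma~\ref{lem:read} shows that the sum in (T3) exceeds $\eta d_u$ with probability at most $e^{-\eta d_u/3}$.
At most $2M^2d_u+1$ colors can occur in (T3).

As $d_u\ge C$ and $C$ is large, these bounds together give
\[
\Pr[u\text{ is not typical}]\le e^{-4d_u/C}+O\Big(\frac{\ind[d_u<C\log n]}{\log n}\Big).
\]
Also $\E(1+D_u/d_u)^2\le5$.
By the Cauchy-Schwarz inequality, the exposed vertices contribute $O(\err(P))$ to $\E\Xi$.
Each unexposed vertex contributes at most $2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:faithful}}\label{app:faithful}
\begin{proof}
Fix $w\ne u$, and condition on $A_{uw}=B_{uw}=1$.
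Then $D_w$ has mean at least $d_w$ and variance at most $d_w$.
The difference $D_w-D'_w$ has mean zero and variance at most $\epsilon_0d_w$.

If $d_w\le\epsilon_0^{-1/2}$, then $D_w=D'_w$ except with probability $\sqrt{\epsilon_0}$.
Otherwise, by Chebyshev's inequality, we have $D_w\ge d_w/2$ and $|D_w-D'_w|\le\epsilon\sqrt{d_w/2}$ except with probability $4\sqrt{\epsilon_0}+2\epsilon_0/\epsilon^2$.
In both cases the stated event makes $(w,w)$ compatible.

Let $X_w$ indicate that $w$ is adjacent to $u$ in at least one graph but is not counted in the definition of a faithful vertex.
For small $\epsilon_0$,
\[
\sum_w\E X_w\le\big(\epsilon_0+4\sqrt{\epsilon_0}+2\epsilon_0/\epsilon^2\big)d_u\le\epsilon d_u/10 .
\]
Each $X_w$ depends only on the pairs containing $w$.
By Lemma~\ref{lem:read}, $\sum_wX_w\le\epsilon d_u/2$ except with probability $e^{-\epsilon d_u/6}$.
Also $D_u\ge d_u/2$ except with probability $e^{-d_u/8}$.
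When both hold, the two neighborhoods of $u$ together contain at least $m_{uu}$ vertices, and at most $\epsilon m_{uu}$ of these are not counted.
So $u$ is faithful.
The two failure probabilities sum to at most $e^{-2d_u/C}$ for large $C$.
\end{proof}

\section{Proof of Lemma~\ref{lem:fixed}}\label{app:fixed}
In this appendix all implied constants are absolute, and $\ell=\lfloor\log n\rfloor$.

\subsection{Random signings}
\begin{theorem}[\cite{latala}, Corollary 1.3 and Remark 1.4]\label{thm:latala}
Let $U$ be an $n\times n$ matrix with independent uniform signs on a set $E$ of positions and zeros elsewhere.
Suppose that $E$ has at most $\Delta'$ positions in each row and each column.
Then
\[
\big(\E\|U\|^{2\ell}\big)^{1/(2\ell)}\le O\Big(\sqrt{\Delta'}+\max_{E'\subseteq E,\ |E'|\le\log n}\|\ind_{E'}\|\Big).
\]
\end{theorem}

Call a graph a \emph{knot} if it has at most $\log n$ edges and minimum degree at least three.

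\begin{lemma}\label{lem:sign}
Let a graph on at most $n$ vertices have maximum degree at most $\Delta'$.
Suppose that $\Delta'\ge\log n$, or that the graph contains no knot.
If $S$ is its adjacency matrix with an independent uniform sign on each edge, then $(\E\|S\|^{2\ell})^{1/(2\ell)}\le O(\sqrt{\Delta'})$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:latala} to the upper triangle of $S$.
In the first case, $\|\ind_{E'}\|\le\sqrt{|E'|}\le\sqrt{\Delta'}$.
In the second case, the graph with edge set $E'$ can be dismantled by repeatedly removing a vertex of degree at most two.
It therefore has an orientation with out-degrees at most two.
The matrix of this orientation has row sums at most $2$ and column sums at most $\Delta'$, so $\|\ind_{E'}\|\le2\sqrt{2\Delta'}$.
\end{proof}

\subsection{Pruning and splitting}
\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
By the usual symmetrization with an independent copy of $H$, the left side of \eqref{fixed} is at most
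\[
2\E\sup_x\sum_{u,v,w,z}Y(uv,wz)\,\sigma_{uw}H_{uw}F_{vz},
\]
where $\sigma_{uw}=\sigma_{wu}$ are independent uniform signs.
By \eqref{coef}, deleting an edge of $H$ changes this supremum by at most $2$.

\emph{Pruning.}
Delete each edge of $H$ that has an endpoint with more than $3\Delta$ neighbors, or with more than $3\eta\Delta$ neighbors in the class of the other endpoint.
Given that an edge is present, Chebyshev's inequality bounds the probability of each of these four events by $1/(\eta\Delta)\le\eta$.

If $\eta\Delta<\log n$, also delete all remaining edges at vertices that lie in a knot of $H$.
A connected knot on $s$ vertices contains a spanning tree and $\lceil s/2\rceil$ further edges.
There are at most $4^s$ rooted plane trees on $s$ vertices, and each has at most $\Delta^{s}$ expected embeddings in $H$ with a given root.
So a given vertex lies in a knot with probability at most
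\[
\sum_{4\le s\le\log n}(4\Delta)^s\Big(\frac{es}{(\log n)^4}\Big)^{s/2}\le\sum_{s\ge4}\Big(\frac{4\sqrt e}{\eta\sqrt{\log n}}\Big)^s\le\eta
\]
for large $n$.
The expected total number of deleted edges is $O(\eta\Delta|R|)$.

Condition on the pruned graph, and let $S$ be its signed adjacency matrix.
Let $S_{\alpha\beta}$ agree with $S$ on $R_\alpha\times R_\beta$ and be zero elsewhere.
Apply Lemma~\ref{lem:sign} to the whole graph, and to the graph of edges between each two classes.
There are at most $n^2$ blocks and $n^{1/\ell}\le e^2$, so
\begin{equation}\label{norms}
\big(\E\|S\|^{2\ell}\big)^{1/(2\ell)}\le O(\sqrt\Delta),\qquad\E\max_{\alpha,\beta}\|S_{\alpha\beta}\|\le O(\sqrt{\eta\Delta}).
\end{equation}

\emph{Splitting.}
Let $F_{\alpha\beta}$ agree with $F$ on $T_\alpha\times T_\beta$ and be zero elsewhere.
By the support condition on $x$, the sum to be bounded is
\[
\sum_{\alpha,\beta}\sum_{u,v,w,z}Y(uv,wz)\,S_{\alpha\beta}(u,w)\,F_{\alpha\beta}(v,z).
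\]
Let $\tau=\eta^{1/4}\sqrt\Delta$.
Using the singular value decomposition, write $F_{\alpha\beta}=F^{\mathrm{lo}}_{\alpha\beta}+F^{\mathrm{hi}}_{\alpha\beta}$, where the second part contains the singular values greater than $\tau$.

\emph{Small singular values.}
The matrix $\mathcal T=\sum_{\alpha,\beta}S_{\alpha\beta}\otimes F^{\mathrm{lo}}_{\alpha\beta}$ is symmetric.
The low parts contribute its quadratic form in the vectors $x_{uv}$, which is at most $\|\mathcal T\|\sum_{u,v}y_{uv}\le\|\mathcal T\|\,|R|$.
Write $\alpha(u)$ for the class of $u$, and take indices cyclically.
Then
\[
\E\tr\mathcal T^{2\ell}=\sum_{u_1,\dots,u_{2\ell}}\E\Big[\prod_iS_{u_iu_{i+1}}\Big]\ \tr\prod_iF^{\mathrm{lo}}_{\alpha(u_i)\alpha(u_{i+1})} .
\]
Every expectation on the right is $0$ or $1$, and every trace is at most $n\tau^{2\ell}$.
Therefore
\[
\E\tr\mathcal T^{2\ell}\le n\tau^{2\ell}\E\tr S^{2\ell}\le n^2\tau^{2\ell}\E\|S\|^{2\ell}.
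\]
By \eqref{norms}, $\E\|\mathcal T\|\le O(\tau\sqrt\Delta)=O(\eta^{1/4}\Delta)$.

\emph{Large singular values.}
Fix $\alpha$ and $\beta$, and write $F^{\mathrm{hi}}_{\alpha\beta}=\sum_i\lambda_if_ig_i^{\mathsf T}$ with orthonormal $f_i$, orthonormal $g_i$, and $\lambda_i>\tau$.
The contribution of this block is
\[
\sum_i\lambda_i\sum_{u\in R_\alpha,\,w\in R_\beta}S_{uw}\Big\langle\sum_vf_i(v)x_{uv},\ \sum_zg_i(z)x_{wz}\Big\rangle .
\]
The vectors in one row of a vector matching are orthogonal, so this is at most
\[
\frac{\|S_{\alpha\beta}\|}{2}\sum_i\lambda_i\Big(\sum_{u\in R_\alpha}\sum_vf_i(v)^2y_{uv}+\sum_{w\in R_\beta}\sum_zg_i(z)^2y_{wz}\Big).
\]
For $v\in T_\alpha$,
\[
\sum_i\lambda_if_i(v)^2\le\frac1\tau\sum_i\lambda_i^2f_i(v)^2\le\frac1\tau\big(F_{\alpha\beta}F_{\alpha\beta}^{\mathsf T}\big)_{vv}=\frac1\tau\sum_{z\in T_\beta}F_{vz}.
\]
Summed over $\beta$, the right side is at most $3\Delta/\tau$.
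The same holds for the $g_i$, summed over $\alpha$.
So all high parts together contribute at most
\[
\frac{3\Delta}{\tau}\,|R|\,\max_{\alpha,\beta}\|S_{\alpha\beta}\|.
\]
By \eqref{norms}, this has expectation $O(\eta^{1/4}\Delta|R|)$.
Adding the deleted edges, the low parts, and the high parts proves \eqref{fixed}.
\end{proof}

\end{document}
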